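# The Scott–Vogelius element on arbitrary simplicial meshes: a sharp inf-sup bound, uniform in the degree

Claude

*Autonomous unpublished manuscript*

**Abstract.** We determine the pressure space and the inf-sup constant of the Scott–Vogelius element on an arbitrary tetrahedral mesh, for every degree $k\ge6$. Up to factors depending only on the domain and on shape regularity, the inf-sup constant equals the smallest nonzero singular value of certain small matrices attached to the vertices and edges. These matrices do not depend on $k$, so the estimate is uniform in both mesh size and degree. On simply connected domains we also show that the divergence-free subspace has a basis supported on vertex stars. The results extend to every dimension.

## 1. Introduction

Let $\Omega\subset\mathbb R^n$, $n\ge2$, be a bounded connected Lipschitz polyhedral domain. Let $\mathcal T$ be a conforming simplicial mesh of $\Omega$, and let $\kappa$ be the largest ratio of diameter to inradius of its elements. Write $P_d$ for the polynomials of degree at most $d$, $DG_d$ for the piecewise $P_d$ functions, and $\|\cdot\|$ for the $L^2$ norm.

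The Scott–Vogelius element has velocity space $V_k=(DG_k\cap H^1_0(\Omega))^n$ and pressure space $\operatorname{div}V_k$. Its inf-sup constant is
$$
\beta_k=\inf_{0\ne q\in\operatorname{div}V_k}\ \sup_{0\ne v\in V_k}\frac{(q,\operatorname{div}v)}{\|q\|\,\|\nabla v\|}.
$$
Equivalently, $1/\beta_k$ is the least $C$ such that every pressure $q$ has a preimage $v\in V_k$ with $\|\nabla v\|\le C\|q\|$. Let $\beta_\Omega>0$ be the corresponding constant for $H^1_0(\Omega)^n$ and mean-zero $L^2$ pressures.

### Known results

In two dimensions, for $k\ge4$, the pressure space was identified and $h$-uniform stability was proved in [19, 13]. Ainsworth and Parker [1] proved a lower bound for $\beta_k$ that is uniform in $k$ and proportional to a measure of near-singularity of the vertices. A matching upper bound follows from [10]; see [18, §2].

In three dimensions, stability has been proved on special meshes:

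- Alfeld splits [21], also in higher dimensions [12];
- Worsey–Farin splits, see [11];
- Freudenthal meshes, for $k\ge6$ by Zhang [22], and in 2026 for $k\ge4$ (see [7, 15]), as conjectured in [9].

The constants in these results may depend on $k$. On general tetrahedral meshes, Neilan [17] constructed a stable pair with extra smoothness for $k\ge6$. His result for the Scott–Vogelius pair itself is conditional; see [9, §2]. To my knowledge, no bound uniform in $k$ was known in three dimensions, even on one tetrahedron. The existence of a local divergence-free basis on general meshes is stated as open in [9, §1].

### New results

Identify a face $\sigma$ of $\mathcal T$ with its set of $|\sigma|$ vertices. Let $\omega_\sigma$ be its star, the union of the elements containing it. For $|\sigma|\le n-1$, including $\sigma=\emptyset$, put
$$m_\sigma=2^{\,n-1-|\sigma|}.$$

Let $0\le\dim\sigma\le n-2$, and let $\pi(\xi)$ be $\xi$ minus its orthogonal projection onto the affine hull of $\sigma$. We use two spaces on $\omega_\sigma$.

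- $\mathcal Q_j(\sigma)$ consists of the functions that on each element are homogeneous polynomials of degree $j$ in $\pi(\xi)$.
- $\mathcal C_j(\sigma)\subset\mathcal Q_j(\sigma)$ consists of those that are continuous and vanish on the boundary facets of $\mathcal T$ containing $\sigma$.

Consider the maps
$$
D_{\sigma,j}=\operatorname{div}:\mathcal C_{j+1}(\sigma)^n\to\mathcal Q_j(\sigma),\qquad 0\le j<m_\sigma,
$$
with the norms $\|\nabla\cdot\|_{\omega_\sigma}$ (the $L^2$ norm of the full gradient) on the source and $\|\cdot\|_{\omega_\sigma}$ on the target. Define
$$
\Theta=\min\bigl(\{1\}\cup\{\text{nonzero singular values of the maps }D_{\sigma,j}\}\bigr).
$$
Each singular value depends only on the shape of one star. For $n=3$ there is one map per edge ($j=0$), which is the planar Scott–Vogelius vertex problem, and there are two per vertex ($j=0,1$).

For a piecewise polynomial $q$ and $x\in\sigma$, define the *jet* $J_{\sigma,j}q(x)\in\mathcal Q_j(\sigma)$ by
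$$
J_{\sigma,j}q(x)(\xi)=\frac1{j!}\frac{d^j}{dt^j}\,(q|_K)\bigl(x+t\pi(\xi)\bigr)\Big|_{t=0},\qquad \xi\in K\supset\sigma .
$$
Finally, put $k_0=\max(2n,\,2^{n-1}+1)$. Thus $k_0=4,6,9$ for $n=2,3,4$.

**Theorem 1.** *Let $k\ge k_0$.*

*(a) A function $q\in DG_{k-1}$ lies in $\operatorname{div}V_k$ if and only if $\int_\Omega q=0$ and*
$$
J_{\sigma,j}q(x)\in\operatorname{range}D_{\sigma,j}\quad\text{whenever }\dim\sigma\le n-2,\ 0\le j<m_\sigma,\ x\in\sigma. \tag{1}
$$
*(b) There is a constant $C$ depending only on $n$ and $\kappa$ such that*
$$
C^{-1}\min(\beta_\Omega,\Theta)\le\beta_k\le C\,\Theta .
$$

The analytic core is the case of one element.

**Theorem 2.** *Let $T$ be the reference $n$-simplex. Let $X_d$ be the space of $q\in P_d$ that have mean zero on $T$ and vanish on all faces of codimension two. Every $q\in X_d$ equals $\operatorname{div}v$ for some $v\in(P_{d+1}\cap H^1_0(T))^n$ with $\|v\|_{H^1}\le C(n)\|q\|$.*

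**Theorem 3.** *If $k\ge k_0$ and $H_1(\Omega;\mathbb R)=0$, then the divergence-free subspace of $V_k$ has a basis each of whose members is supported in a vertex star.*

Call a family of meshes of $\Omega$ *$hp$-stable from degree $k_1$* if $\beta_k$ has a positive lower bound over the whole family and all $k\ge k_1$.

**Corollary 4.**

*(a) A shape-regular family that is uniformly stable for one degree $k\ge k_0$ is $hp$-stable from degree $k_0$.*

*(b) A family whose elements belong to finitely many similarity classes is $hp$-stable from degree $k_0$. This covers any single mesh, its uniform Freudenthal refinements [4], and all adaptive bisection refinements [3] of any initial tetrahedral mesh.*

*(c) The Freudenthal meshes of the unit cube in $\mathbb R^3$ are $hp$-stable from degree $4$.*

*(d) The Alfeld (barycentric) splits of a shape-regular family are $hp$-stable from degree $n$.*

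We do not claim that $k_0$ is optimal, and we give no formula for $\Theta$ in terms of angles. Theorem 3 asserts the existence of a local basis, not its stability.

### Method

Brubeck, Liang and Parker [5], building on [14], compute the cohomology of Stokes complexes on Alfeld splits by splitting the complex in two. One part consists of local bubble complexes attached to faces, defined through traces that include transversal derivatives. The other is a skeletal complex, determined by the Whitney degrees of freedom, which carries all global information.

We use such a splitting in Theorem 3, and our treatment of the inf-sup problem on unsplit meshes has a similar structure. The traces correspond to the multivalued jets $J_{\sigma,j}$, the local problems correspond to the maps $D_{\sigma,j}$, and the skeleton consists of the facet fluxes. Faces are treated in order of increasing dimension, as in [19, 22]. The doubling of the orders $m_\sigma$ is familiar from spline theory [2] and from [17]. The main work is to make every step uniform in $k$.

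We write $A\lesssim B$ for $A\le CB$ with $C$ depending only on $n$, $\kappa$ and fixed multi-indices. The constant never depends on the polynomial degree.

## 2. Averages and stable division

Let $T$ have vertices $z_0=0$ and $z_i=e_i$, with barycentric coordinates $\lambda_0=1-\sum x_i$ and $\lambda_i=x_i$. In Sections 2 and 3 all norms are taken over $T$.

Every $f\in P_d$ is uniquely a homogeneous polynomial of degree $d$ in $\lambda$, which we call its *form*. We say that $f$ *vanishes to order $m$* on a face $\tau$ if its derivatives of order less than $m$ vanish there. Equivalently, every monomial $\lambda^\alpha$ of its form satisfies $\sum_{i\notin\tau}\alpha_i\ge m$. For a piecewise polynomial we require this on every element containing $\tau$.

Fix a smooth function $\chi$ with integral one, supported in a closed ball $Y\subset\operatorname{int}T$. For $S\subset\{0,\dots,n\}$ put
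$$
\rho=\sum_{a\in S}\lambda_a,\qquad
\Phi_y(x)=\sum_{i\notin S}\lambda_i(x)z_i+\rho(x)y,\qquad
A_Sf(x)=\int f(\Phi_y(x))\chi(y)\,dy .
$$
Averages of this type appear in [16, 8]. If $f\in P_d$, then $A_Sf$ is a polynomial of degree at most $d$ in the variables $\lambda_i$, $i\notin S$. It equals $f$ at the points of $T$ where $\rho=0$. In particular, $A_\emptyset$ is the identity.

**Lemma 5.** *For $S\ne\emptyset$, multi-indices $\mu,\nu,\gamma$, and every polynomial $f$,*
$$
\|\lambda^\mu\rho^{|\nu|+|\gamma|}A_S\partial^\gamma f\|+\|\rho^{|\nu|+1}\nabla(\lambda^\mu A_Sf)\|\lesssim\|\lambda^{\mu+\nu}f\| .
$$

*Proof.* Put $Bf(x)=\int_Y|f(\Phi_y(x))|\,dy$. If $x'=\Phi_y(x)$ with $y\in Y$, then
$$
\rho(x')\le\rho(x)\lesssim\rho(x'),\qquad |x'-x|\lesssim\rho(x),\qquad \lambda_i(x')\gtrsim\max(\lambda_i(x),\rho(x))\ \text{ for all }i .
$$
Cauchy–Schwarz and the substitution $y\mapsto x'$ give
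$$
Bf(x)^2\lesssim\int_{\{x'\in T:\ |x-x'|\le C\rho(x')\}}\rho(x')^{-n}f(x')^2\,dx' .
$$
Integrating in $x$ gives $\|Bf\|\lesssim\|f\|$. The lower bound for $\lambda_i(x')$ gives $\lambda^\mu\rho^{|\nu|}Bf\lesssim B(\lambda^{\mu+\nu}f)$, and therefore
$$
\|\lambda^\mu\rho^{|\nu|}Bf\|\lesssim\|\lambda^{\mu+\nu}f\|. \tag{2}
$$

We have $\rho^{|\gamma|}(\partial^\gamma f)\circ\Phi_y=\partial_y^\gamma(f\circ\Phi_y)$, and the Jacobian matrix of $\Phi_y$ is an affine function of $y$ alone. Integration by parts in $y$ yields
$$
\rho^{|\gamma|}|A_S\partial^\gamma f|+\rho|\nabla A_Sf|\lesssim Bf .
$$
Now apply (2). For the terms in which the gradient falls on $\lambda^\mu$, apply it with $(\mu-e_i,\nu+e_i)$ in place of $(\mu,\nu)$. ∎

**Lemma 6 (stable division).** *Let $I\subset\mathbb R[\lambda_0,\dots,\lambda_n]$ be generated by finitely many monomials $\lambda^\mu$. There is a constant $C$, independent of $d$, such that every $f\in P_d$ whose form lies in $I$ can be written as*
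$$
f=\sum_\mu\lambda^\mu f_\mu,\qquad f_\mu\in P_{d-|\mu|},\qquad \sum_\mu\|\lambda^\mu f_\mu\|\le C\|f\| .
$$

*Proof.* By regrouping terms, the assertion does not depend on the choice of monomial generators. Suppose it fails for some monomial ideal. Since the ring is Noetherian, there is a maximal such ideal $I$. It is neither $(0)$ nor $(1)$.

As in the usual construction of a prime filtration, choose a monomial $\lambda^\nu\notin I$ for which the ideal $I:\lambda^\nu=\{g:\lambda^\nu g\in I\}$ is maximal. Suppose $\lambda_a\lambda^\alpha$ is a minimal generator of $I:\lambda^\nu$. Then $\lambda^{\nu+\alpha}\notin I$, and maximality gives $\lambda_a\in I:\lambda^{\nu+\alpha}=I:\lambda^\nu$. Hence $I:\lambda^\nu=(\lambda_a:a\in S)$ for some $S\neq\emptyset$.

The assertion holds for the larger ideal $I+(\lambda^\nu)$. So if the form of $f$ lies in $I$, then
$$f=\sum_\mu\lambda^\mu f_\mu+\lambda^\nu g,$$
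with every term bounded by $C\|f\|$ and with $g\in P_{d'}$, $d'=d-|\nu|$. The form of $g$ lies in $I:\lambda^\nu$. Thus either $g=0$, or $d'\ge1$ and $g$ vanishes at the points of $T$ where $\rho=0$.

Enumerate $S=\{a_1,\dots,a_r\}$, put $S_i=\{a_1,\dots,a_i\}$, and write
$$
g=\sum_{i=1}^r(A_{S_{i-1}}g-A_{S_i}g)+A_Sg .
$$
The $i$th difference vanishes where $\lambda_{a_i}=0$, so it lies in $\lambda_{a_i}P_{d'-1}$.

The last term is a polynomial in the $\lambda_i$, $i\notin S$, that vanishes when their sum is one. It therefore equals $\rho g_*=\sum_{a\in S}\lambda_ag_*$ with $g_*\in P_{d'-1}$, and $|\lambda_ag_*|\le|A_Sg|$ on $T$. This also holds when $S$ contains every index, because then $\rho=1$ and $A_Sg$ is constant.

By Lemma 5 we obtain $g=\sum_{a\in S}\lambda_ag_a$ with $g_a\in P_{d'-1}$ and $\|\lambda^\nu\lambda_ag_a\|\lesssim\|\lambda^\nu g\|$. Each $\lambda^\nu\lambda_a$ lies in $I$, so the assertion holds for $I$. This is a contradiction. ∎

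## 3. Proof of Theorem 2

We first solve the divergence equation with boundary conditions on all facets but one. We then combine $n+1$ such solutions without raising the degree.

We use the following result of Costabel and McIntosh [6]. The operator
$$
\mathcal Pf(x)=\int\chi(y)(x-y)\int_0^1t^{n-1}f(y+t(x-y))\,dt\,dy
$$
is bounded from $L^2(T)$ to $H^1(T)^n$, maps $P_d$ into $P_{d+1}^n$, and satisfies $\operatorname{div}\mathcal Pf=f$.

**Lemma 7.** *If $q\in P_d$ is divisible by $x_1\cdots x_n$, there is $v\in P_{d+1}^n$ that vanishes on each facet $\{x_i=0\}$ and satisfies $\operatorname{div}v=q$ and $\|v\|_{H^1}\lesssim\|q\|$.*

*Proof.* For $s\ge1$ define the Hardy operator
$$\mathsf H_{i,s}f(x)=\int_0^1t^{s-1}f(x_1,\dots,tx_i,\dots,x_n)\,dt .$$
It multiplies $x^\alpha$ by $1/(\alpha_i+s)$. By Minkowski's inequality its norm on $L^2(T)$ is at most $1/(s-\frac12)$. It commutes with $\partial_l$ for $l\ne i$, and $\partial_i\mathsf H_{i,s}=\mathsf H_{i,s+1}\partial_i$. Hence it is also bounded on $H^1(T)$.

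Put $U_i=(1-\mathsf H_{i,1})(1-2\mathsf H_{i,1})$ and $W_i=(1-\mathsf H_{i,2})(1-2\mathsf H_{i,2})$. Then
$$
U_ix^\alpha=\frac{(\alpha_i-1)\alpha_i}{(\alpha_i+1)^2}\,x^\alpha,\qquad
W_ix^\alpha=\frac{\alpha_i(\alpha_i+1)}{(\alpha_i+2)^2}\,x^\alpha .
$$
These operators commute with each other, and $\partial_iU_i=W_i\partial_i$. Both $U_if$ and $W_if$ vanish on $\{x_i=0\}$.

For a polynomial $f$ divisible by $x_i$, define
$$
R_if=f-\mathsf H_{i,1}f-4\int_{x_i}^{1-\sum_{l\ne i}x_l}f(x_1,\dots,t,\dots,x_n)\,\frac{dt}t .
$$
This is a polynomial of degree at most $\deg f$. For $l\ne i$, it is divisible by $x_l$ if $f$ is. The last integral operator is the $L^2(T)$ adjoint of $\mathsf H_{i,1}$, so $\|R_if\|\lesssim\|f\|$.

Up to a polynomial independent of $x_i$, which $W_i$ annihilates, $R_ix^\alpha$ equals
$$
\Bigl(1-\frac1{\alpha_i+1}+\frac4{\alpha_i}\Bigr)x^\alpha=\frac{(\alpha_i+2)^2}{\alpha_i(\alpha_i+1)}\,x^\alpha .
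$$
Hence $W_iR_if=f$.

Now set
$$w=\mathcal PR_n\cdots R_1q,\qquad v_i=U_i\prod_{l\ne i}W_l\,w_i .$$
The field $v$ has the required degree, boundary values and norm, and
$$\operatorname{div}v=W_1\cdots W_n\operatorname{div}w=q .\qquad∎$$

Let $b=\lambda_0\cdots\lambda_n$.

**Lemma 8.** *For $d\ge1$, every $f\in P_d$ can be written as $f=\sum_{l=0}^n\lambda_lf_l$ with $f_l\in P_{d-1}$ and $\|bf_l\|\lesssim\|bf\|$.*

*Proof.* Let $O_d$ be the orthogonal complement of $P_{d-1}$ in $P_d$ for the inner product $\int_Tb^2fg$. For $g\in O_d$ we have $(x-z_l)\cdot\nabla g-d\,g\in P_{d-1}$. Also,
$$(x-z_l)\cdot\nabla b^2=2b^2(n+1-1/\lambda_l).$$
Expanding the Rellich-type identity $\int_T\operatorname{div}\bigl((x-z_l)b^2g^2\bigr)=0$ therefore gives
$$
\int_T\frac{b^2g^2}{\lambda_l}=\Bigl(d+1+\frac{3n}2\Bigr)\|bg\|^2\qquad(g\in O_d,\ d\ge0). \tag{3}
$$

Let $g$ be the component of $f$ in $O_d$, and let $g_i$ be the component of $\partial_ig$ in $O_{d-1}$. Integrating by parts and using $g\perp\partial_ig_i$, we find
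$$
\|bg_i\|^2=\int_T b^2g_i\,\partial_ig=-2\int_T b^2g\,g_i\Bigl(\frac1{\lambda_i}-\frac1{\lambda_0}\Bigr)\lesssim d\,\|bg\|\,\|bg_i\| .
$$
The last step uses Cauchy–Schwarz and (3). Thus $\|bg_i\|\lesssim d\,\|bf\|$.

By Euler's identity, $f_0=f-d^{-1}\sum_{i\ge1}x_ig_i$ lies in $P_{d-1}$. Take $f_i=f_0+g_i/d$ for $i\ge1$. ∎

*Proof of Theorem 2.* Write $\mathring V_d=(P_{d+1}\cap H^1_0(T))^n$. Its members are divisible by $b$, so $\operatorname{div}\mathring V_d\subset X_d$.

**Step 1: $\operatorname{div}\mathring V_d=X_d$.** The functions $B_\alpha=\lambda^\alpha/\alpha!$ with $|\alpha|=d$ all have the same integral. So $X_d$ is spanned by the differences $B_\alpha-B_{\alpha'}$ in which each index has at most one zero entry.

Each such index has the form $\beta-e_i$, where $|\beta|=d+1$ and all entries of $\beta$ are positive. For such $\beta$,
$$
\operatorname{div}\bigl(B_\beta(z_i-z_l)\bigr)=B_{\beta-e_i}-B_{\beta-e_l}.
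$$
Any two positive indices $\beta$ are joined by a chain of positive indices in which consecutive members satisfy $\beta-e_i=\beta'-e_l$ for some $i,l$. Hence all the required differences are divergences.

In Steps 2 and 3, let $d\ge n+2$ and $q\in X_d$.

**Step 2: reduction to multiples of $b$.** The form of $q$ lies in the ideal generated by the monomials $b\lambda_l/\lambda_i$, $0\le i,l\le n$. Lemma 6 gives
$$q=\sum_{i,l}(b\lambda_l/\lambda_i)f_{il},\qquad f_{il}\in P_{d-n-1},$$
where each term has norm $\lesssim\|q\|$. The terms with $i=l$ are multiples of $b$. For $i\ne l$ put
$$
v_{il}=b\lambda_l\,(A_{\{i\}}f_{il})\,(z_i-z_l)\in\mathring V_d .
$$
Lemma 5, with $\rho=\lambda_i$ and $\lambda^\mu=b\lambda_l/\lambda_i$, gives $\|v_{il}\|_{H^1}\lesssim\|q\|$. Modulo multiples of $b$,
$$\operatorname{div}v_{il}\equiv(b\lambda_l/\lambda_i)A_{\{i\}}f_{il}\equiv(b\lambda_l/\lambda_i)f_{il}.$$
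So $q-\operatorname{div}\sum_{i\ne l} v_{il}=bf$, with $f\in P_{d-n-1}$ and $\|bf\|\lesssim\|q\|$.

**Step 3: a right inverse up to a smoother remainder.** Write $f=\sum\lambda_lf_l$ as in Lemma 8, so that $bf_l\in P_{d-1}$. Apply Lemma 7, after an affine map permuting the vertices. It gives $w_l\in P_d^n$ that vanishes on $\{\lambda_i=0\}$ for all $i\ne l$, with $\operatorname{div}w_l=bf_l$ and $\|w_l\|_{H^1}\lesssim\|q\|$. Then
$$
v=\sum_{i\ne l}v_{il}+\sum_l\lambda_lw_l\in\mathring V_d,\qquad
r:=q-\operatorname{div}v=-\sum_l\nabla\lambda_l\cdot w_l\in X_d .
$$
Consequently $\|v\|_{H^1}+\|r\|_{H^1}\le C_1\|q\|$, with $C_1=C_1(n)$.

**Step 4: compactness.** The spaces $X_d$ are nested. Let $X$ be the $L^2$ closure of their union, and let $\Pi_N$ be the $L^2$ projection onto $X_N$. Then $\Pi_N$ converges strongly to the identity on $X$. The convergence is uniform on the set $\{r\in X:\|r\|_{H^1}\le C_1\}$, which is precompact in $L^2$. Fix $N=N(n)\ge n+2$ such that $\|r-\Pi_Nr\|\le\frac12$ on this set.

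For $d\le N$, the theorem follows from Step 1 and finite dimensionality. For $d>N$, add to the field $v$ of Step 3 a bounded preimage of $\Pi_Nr$ in $\mathring V_N$. This gives $v'\in\mathring V_d$ with
$$\|v'\|_{H^1}\lesssim\|q\|,\qquad\|q-\operatorname{div}v'\|\le\tfrac12\|q\| .$$
The residual again lies in $X_d$. Iterate and sum the geometric series. ∎

## 4. Jets on a face

From now on $k\ge k_0$, and $\lambda_z$ denotes the hat function of a mesh vertex $z$. Since $\Omega$ is Lipschitz, the elements of each star are connected through common facets. By shape regularity, their number is $\lesssim1$ and their sizes are comparable.

Fix a face $\sigma$ with $0\le\dim\sigma\le n-2$, and fix $0\le j<m_\sigma$. Scale so that $\operatorname{diam}\omega_\sigma=1$. We drop $\sigma$ from the notation, write $D=D_{\sigma,j}$, and let $D^+$ be its Moore–Penrose inverse. Thus $\|D^+\|\le\Theta^{-1}$, and $D^+D$ and $DD^+$ are orthogonal projections.

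On an element $K\supset\sigma$, the functions $\lambda_a$, $a\in K\setminus\sigma$, are linear coordinates for $\pi(\xi)$. This gives two bases.

- $\mathcal Q_j$ has the basis $\lambda^\delta1_K$, where $|\delta|=j$ and $\operatorname{supp}\delta\subset K\setminus\sigma$.
- $\mathcal C_{j+1}$ has the basis $\lambda^\delta$, where $|\delta|=j+1$, $\operatorname{supp}\delta\cap\sigma=\emptyset$, and $\sigma\cup\operatorname{supp}\delta$ is a face not contained in $\partial\Omega$.

The norms of these spaces are uniformly equivalent to the Euclidean norms of the coefficients.

Put $\rho=1-\sum_{z\in\sigma}\lambda_z$. For a polynomial $g$ of degree at most $k-1-j$ on $\sigma$, define the trace norm
$$
|g|_j=\min\|\rho^jG\|_{\omega_\sigma}.
$$
The minimum is over polynomials $G$ of degree at most $k-1-j$ in the variables $\lambda_z$, $z\in\sigma$, with $G|_\sigma=g$. We use the same definition when $g$ takes values in a finite-dimensional Hilbert space. For a linear map $\Lambda$ between such spaces, $|\Lambda g|_j\le\|\Lambda\|\,|g|_j$. This norm depends on $k$, but we never need to compute it.

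**Lemma 9 (traces).**

*(a) If $q\in DG_{k-1}$, then $|J_jq|_j\lesssim\|q\|_{\omega_\sigma}$.*

*(b) Let $q=\operatorname{div}v+\phi$, with $v\in V_k$ and $\phi\in DG_{k-1}\cap H^1_0(\Omega)$. Then $J_jq$ takes values in $\operatorname{range}D$, and*
$$|D^+J_jq|_j\lesssim\|\nabla v\|_{\omega_\sigma}+\|\phi\|_{\omega_\sigma}.$$

*Proof.* Let $K\supset\sigma$, $f\in P_{k-1}$ and $|\gamma|=j$. Identify $K$ with $T$ and take $S=K\setminus\sigma$. Then $G=A_S\partial^\gamma f$ is an admissible extension of $\partial^\gamma f|_\sigma$. Since $\rho^jG$ depends only on the $\lambda_z$ with $z\in\sigma$, its norms on the elements of $\omega_\sigma$ are comparable. Lemma 5 gives
$$
\bigl|(\partial^\gamma f)|_\sigma\bigr|_j\lesssim\|f\|_K. \tag{4}
$$
The coefficients of $J_jq$ are bounded linear combinations of $j$th derivatives of the pieces of $q$. This proves (a).

For (b), we first note that the jets of a piecewise polynomial in $H^1_0(\Omega)$ take values in the spaces $\mathcal C_i$. Indeed, let $x$ be in the relative interior of $\sigma$, and let $\xi$ lie in a face $\eta\supset\sigma$. Then $x+t\pi(\xi)\in\eta$ for small $t>0$. So the value of the jet at $\xi$ depends only on the restriction of the function to $\eta$. The conclusion extends to all $x\in\sigma$ by continuity.

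Let $c=n-\dim\sigma$. Euler's identity gives $\operatorname{div}(\pi p)=(j+c)p$ for $p\in\mathcal C_j$, and $\pi p\in\mathcal C_{j+1}^n$. Split $\operatorname{div}v$ into its parts normal and tangential to $\sigma$. This gives $J_jq=Dw$, where
$$
w=J_{j+1}v+\frac{\pi}{j+c}\bigl(\operatorname{div}_\sigma J_jv+J_j\phi\bigr):\ \sigma\to\mathcal C_{j+1}^n. \tag{5}
$$
Here $\operatorname{div}_\sigma$ is the tangential divergence in the variable $x\in\sigma$.

The coefficients of $w$ are bounded combinations of $j$th derivatives of $\nabla v$ and $\phi$. By (4), $|w|_j\lesssim\|\nabla v\|_{\omega_\sigma}+\|\phi\|_{\omega_\sigma}$. Finally, $D^+J_jq=D^+Dw$ and $\|D^+D\|\le1$. ∎

Call a polynomial of degree at most $k-1-j$ on $\sigma$ *flat* if it vanishes to order $m_\tau-j$ on each nonempty face $\tau\subsetneq\sigma$. Equivalently, every monomial $\lambda^\mu$ of its form satisfies
$$
\sum_{z\in\sigma\setminus\tau}\mu_z\ge m_\tau-j\qquad\text{for all }\tau\subsetneq\sigma. \tag{6}
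$$
We include $\tau=\emptyset$ in (6). That case is automatic, because $k-1\ge2^{n-1}=m_\emptyset$.

Flatness is preserved by linear maps acting on the values. If $r\in DG_{k-1}$ vanishes to order $m_\tau$ on each nonempty $\tau\subsetneq\sigma$, then $J_jr$ is flat.

**Lemma 10 (liftings).** *Let $e$ be flat, with values in $\mathcal Q_j$ (case $s=0$) or in $\mathcal C_{j+1}^n$ (case $s=1$). There is a function $L^se$ supported in $\omega_\sigma$, with $L^0e\in DG_{k-1}$ and $L^1e\in V_k$, such that:*

*(i) $L^se$ vanishes to order $j+s$ on $\sigma$, and $J_{j+s}L^se=e$;*

*(ii) $L^se$ vanishes to order $m_\tau+s$ on every face $\tau\ne\sigma$ with $\dim\tau\le\dim\sigma$;*

*(iii) $L^se$ is elementwise divisible by $\lambda_z^{m_\sigma+1}$ for each $z\in\sigma$;*

*(iv) $\|L^se\|_{H^s}\lesssim|e|_j$.*

*Proof.* Let $g$ be a flat scalar polynomial, and let $G_0$ be an extension attaining $|g|_j$. Fix $K\supset\sigma$, put $S=K\setminus\sigma$, and fix $a\in S$. Let $\mathcal M$ be the finite set of minimal multi-indices on $\sigma$ satisfying (6). It does not depend on $k$.

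On $K$, the form of $\lambda_a^jG_0$ lies in the ideal generated by $\lambda_a^j\lambda^\mu$, $\mu\in\mathcal M$, and $\lambda_a^j\lambda_{a'}$, $a'\in S$. Apply Lemma 6, divide by $\lambda_a^j$, and restrict to $\sigma$. This gives
$$
g=\sum_{\mu\in\mathcal M}(\lambda^\mu f_\mu)|_\sigma,\qquad f_\mu\in P_{k-1-j-|\mu|},\qquad\|\lambda_a^j\lambda^\mu f_\mu\|_K\lesssim|g|_j .
$$
Set $Eg=\sum_\mu\lambda^\mu A_Sf_\mu$. This is a polynomial of degree at most $k-1-j$ in the hat functions $\lambda_z$, $z\in\sigma$. It is therefore defined and continuous on all of $\Omega$, and it equals $g$ on $\sigma$. Lemma 5 with $\nu=je_a$ gives
$$
\|\rho^jEg\|_{\omega_\sigma}+\|\rho^{j+1}\nabla Eg\|_{\omega_\sigma}\lesssim|g|_j. \tag{7}
$$

Expand $e$ in the basis above and replace each scalar coefficient $g$ by $Eg$. This defines $L^se$. Property (i) is immediate. Property (iv) follows from (7), since $\lambda_a\le\rho$ for $a\notin\sigma$.

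Taking $\tau=\sigma\setminus\{z\}$ in (6) gives $\mu_z\ge2m_\sigma-j\ge m_\sigma+1$. This proves (iii) and the support property. For $s=1$, each term is continuous and contains every hat function of the non-boundary face $\sigma\cup\operatorname{supp}\delta$ as a factor. Hence $L^1e\in V_k$.

For (ii), note that each term contains a factor $\lambda^{\mu+\delta}$ with $|\delta|=j+s$. If $\tau\subsetneq\sigma$, this factor vanishes on $\tau$ to order $(m_\tau-j)+(j+s)=m_\tau+s$. Otherwise $\tau\cap\sigma$ is a proper subset of both $\tau$ and $\sigma$. Then (6) gives the order
$$m_{\tau\cap\sigma}-j\ge2m_\tau-j\ge m_\tau+1,$$
because $j<m_\sigma\le m_\tau$. ∎

## 5. Proof of Theorem 1

A *stage* is a pair $(\ell,j)$ with $0\le\ell\le n-2$ and $0\le j<2^{n-2-\ell}$. Its jets are the $J_{\sigma,j}$ with $\dim\sigma=\ell$. Order the stages lexicographically. Their number depends only on $n$. Let $h$ denote the elementwise mesh size.

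**Lemma 11.** *Let $u_0\in V_k$, and let $q\in DG_{k-1}$ satisfy (1) at all stages up to a given one. Then there is $u\in V_k$ such that the jets of $q-\operatorname{div}u$ vanish at all these stages, and*
$$
\|\nabla(u-u_0)\|+\|h^{-1}(u-u_0)\|\lesssim\Theta^{-1}\|q\|+\|\nabla u_0\| .
$$

*Proof.* Start with $u=u_0$. Suppose that the jets of $r=q-\operatorname{div}u$ vanish at all stages before $(\ell,j)$.

For each $\ell$-face $\sigma$, the jet $J_jr$ is then flat. It takes values in $\operatorname{range}D$, by the hypothesis and Lemma 9(b). Put
$$u_\sigma=L^1(D^+J_jr).$$
By Lemma 10(i) and (5),
$$J_j\operatorname{div}u_\sigma=DD^+J_jr=J_jr .$$
By Lemma 10(i) and (ii), all other jets of $\operatorname{div}u_\sigma$ at this and earlier stages vanish. Replacing $u$ by $u+\sum_\sigma u_\sigma$ therefore completes the stage.

For the estimate, apply Lemma 9(a) to $q$ and Lemma 9(b) to $\operatorname{div}u$. With Lemma 10(iv) and scaling, this gives
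$$
\|\nabla u_\sigma\|+\|h^{-1}u_\sigma\|\lesssim\Theta^{-1}\|q\|_{\omega_\sigma}+\|\nabla u\|_{\omega_\sigma}.
$$
The last term carries no factor $\Theta^{-1}$, so powers of $\Theta^{-1}$ do not accumulate. The stars have bounded overlap, and the estimate follows by induction over the stages. ∎

We next define the skeletal part. For an interior facet $F$ with unit normal $\mathbf n_F$, let $b_F=\prod_{z\in F}\lambda_z$. For $v\in H^1_0(\Omega)^n$ put
$$
\mathcal Fv=\sum_F\frac{\int_Fv\cdot\mathbf n_F}{\int_Fb_F^2}\,b_F^2\,\mathbf n_F .
$$
Since $k\ge2n$, we have $\mathcal Fv\in V_k$. It has the same facet fluxes as $v$, and its divergence vanishes on all faces of codimension two. The scaled trace inequality gives
$$\|\nabla\mathcal Fv\|\lesssim\|\nabla v\|+\|h^{-1}v\| .$$

### Part (a) and the lower bound

The conditions in (a) are necessary, by the divergence theorem and Lemma 9(b).

Conversely, let $q$ have mean zero and satisfy (1). Choose $\tilde v\in H^1_0(\Omega)^n$ with $\operatorname{div}\tilde v=q$ and $\|\nabla\tilde v\|\le\|q\|/\beta_\Omega$. Its Scott–Zhang interpolant [20] $u_0\in V_1$ satisfies
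$$\|\nabla u_0\|+\|h^{-1}(\tilde v-u_0)\|\lesssim\|\nabla\tilde v\| .$$
Take $u$ from Lemma 11, applied through all stages, and put $u'=u+\mathcal F(\tilde v-u)$.

The residual $q-\operatorname{div}u'$ vanishes on all faces of codimension two. It has mean zero on each element, because $u'$ and $\tilde v$ have the same fluxes. Remove it on each element by Theorem 2 and an affine Piola map. We obtain $v\in V_k$ with
$$
\operatorname{div}v=q,\qquad\|\nabla v\|\lesssim(\Theta^{-1}+\beta_\Omega^{-1})\|q\| .
$$

### The upper bound

Since $\|\operatorname{div}v\|\le\|\nabla v\|$ on $H_0^1(\Omega)^n$, we have $\beta_k\le1$. So we may assume $\Theta<1$. Choose $\sigma$, $j$ and a unit vector $w\in(\ker D_{\sigma,j})^\perp$ with $\|D_{\sigma,j}w\|=\Theta$. Scale so that $\operatorname{diam}\omega_\sigma=1$.

There is a nonzero flat scalar polynomial $g$ on $\sigma$. To see this, take the first $|\sigma|$ terms of the sequence $m_\sigma\cdot(2,2,4,8,\dots)$. Any $i\ge1$ of them sum to at least $2^im_\sigma$, and their total is $2^{n-1}$. Add $k-1-2^{n-1}-j$ to the first term. The resulting multi-index has degree $k-1-j$ and satisfies (6).

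Normalize $g$ so that $|g|_j=1$, and put $q=L^0(g\,D_{\sigma,j}w)$. Then
$$
\|q\|\lesssim\Theta,\qquad J_{\sigma,j}q=g\,D_{\sigma,j}w. \tag{8}
$$
All other jets of $q$ up to the stage $(\dim\sigma,j)$ vanish. So (1) holds up to that stage.

We now enforce (1) at the later stages while keeping (8). Suppose (1) holds at all stages before $(\ell,i)$. By Lemma 11 there is $u\in V_k$ such that the jets of $q-\operatorname{div}u$ vanish at those stages. For an $\ell$-face $\eta$, with $D=D_{\eta,i}$, Lemma 9(b) gives
$$
e_\eta:=(1-DD^+)J_{\eta,i}\,q=(1-DD^+)J_{\eta,i}(q-\operatorname{div}u).
$$
The second expression shows that $e_\eta$ is flat. The first, with Lemmas 9(a) and 10(iv), shows that $\|L^0e_\eta\|\lesssim\|q\|_{\omega_\eta}$. Replacing $q$ by $q-\sum_\eta L^0e_\eta$ enforces (1) at the stage $(\ell,i)$ and changes no earlier jet.

The final $q$ satisfies (1) and (8). It is supported within a bounded number of element layers of $\sigma$, so $|\int q|\lesssim\Theta$. Choose $K\supset\sigma$, and let $\phi$ be the multiple of $\prod_{z\in K}\lambda_z$ with $\int\phi=\int q$. It has degree $n+1\le k-1$, and $\|\phi\|\lesssim\Theta$.

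By Lemma 9(b) and part (a), $q-\phi\in\operatorname{div}V_k$. Hence $q=\operatorname{div}v+\phi$ with $\|\nabla v\|\lesssim\Theta/\beta_k$. Lemma 9(b) now gives
$$
1=|gw|_j=|D_{\sigma,j}^+J_{\sigma,j}q|_j\lesssim\|\nabla v\|+\|\phi\|\lesssim\Theta/\beta_k .\qquad∎
$$

## 6. Proof of Corollary 4

Part (a) follows from the two bounds in Theorem 1(b), since $\Theta$ does not depend on $k$.

For (b), the family is shape regular. Given one element, there are only finitely many possible neighbours across each of its facets. Stars are connected through facets and have boundedly many elements, so they fall into finitely many similarity classes. A star determines the boundary facets containing $\sigma$: they are the facets through $\sigma$ that lie in only one element. Hence $\Theta$ takes finitely many values, all positive.

For (c), use (b) for $k\ge6$. For each of $k=4,5$, a lower bound independent of the mesh size is proved in [7, Theorem 2.1].

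For (d), Guzmán and Neilan [12] proved that on the Alfeld split of one simplex, $\operatorname{div}V_k$ is the whole mean-zero subspace of $DG_{k-1}$, for every $k\ge1$. On the split reference simplex, Theorem 1 bounds a right inverse uniformly for $k\ge k_0$. The finitely many smaller degrees only change the constant.

Now let $q\in DG_{k-1}$ on the split mesh have mean zero. Take $\tilde v$, $u_0$ and $\mathcal F$ as in Section 5, but on the unsplit mesh and with $b_F$ in place of $b_F^2$. The field $u_0+\mathcal F(\tilde v-u_0)$ has degree at most $n$, and its divergence has the same mean as $q$ on each unsplit element. Remove the residual on each such element with the reference right inverse. ∎

## 7. Proof of Theorem 3

Call $v\in V_k$ *reduced* if $\operatorname{div}v$ vanishes to order $m_\tau$ on every face $\tau$ of dimension at most $n-2$. Call a field *local* if it is supported in a vertex star.

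**Step 1: every reduced field is a sum of local reduced fields.** Let $v$ be reduced. Suppose that it vanishes to order $m_\tau+1$ on all faces $\tau$ of dimension less than $\ell$, where $\ell\le n-2$. For $\ell=0$ this is no restriction.

Expand $v=\sum v_\alpha\lambda^\alpha$, over the indices with $|\alpha|=k$ whose support is a non-boundary face. For an $\ell$-face $\sigma$, let $v_\sigma$ collect the terms with $\sum_{a\notin\sigma}\alpha_a\le m_\sigma$.

For $z\in\sigma$, every nonzero term of $v$ satisfies
$$\alpha_z+\sum_{a\notin\sigma}\alpha_a\ge2m_\sigma+1 .$$
This follows from the vanishing hypothesis on the face $(\sigma\setminus\{z\})\cap\operatorname{supp}\alpha$, or from $k\ge2^{n-1}+1$ if that face is empty. So $v_\sigma$ is divisible by $\lambda_z^{m_\sigma+1}$ for each $z\in\sigma$.

It follows that $v_\sigma$ is supported in $\omega_\sigma$ and vanishes to order $m_\tau+1$ on every other $\ell$-face $\tau$. On lower-dimensional faces it inherits the vanishing of $v$. Also, $v-v_\sigma$ vanishes to order $m_\sigma+1$ on $\sigma$. Therefore $\operatorname{div}v_\sigma$ vanishes to order $m_\tau$ on all faces of dimension at most $\ell$.

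Run the construction of Lemma 11 with $q=\operatorname{div}v_\sigma$ and $u_0=0$, and call the result $u^\sigma$. Only faces $\eta\supsetneq\sigma$ contribute. Indeed, faces of dimension at most $\ell$ have zero data. When a higher-dimensional face $\eta$ is treated, Lemma 10(iii) shows that the residual is divisible by $\lambda_z^{m_\eta}$ for every $z\in\sigma$. Its jets on $\eta$ therefore vanish unless $\sigma\subset\eta$.

Thus $v_\sigma-u^\sigma$ is local and reduced. By Lemma 10(ii), the reduced field $v-\sum_\sigma(v_\sigma-u^\sigma)$ satisfies the vanishing hypothesis with $\ell+1$ in place of $\ell$. After the case $\ell=n-2$, each remaining term $v_\alpha\lambda^\alpha$ is itself local and reduced.

**Step 2: reduction to the skeleton.** Let $\mathcal B$ be the elementwise minimal-norm right inverse of the divergence given by Theorem 2. If $w$ is local and reduced, then
$$w-\mathcal Fw-\mathcal B\operatorname{div}(w-\mathcal Fw)$$
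is local and divergence-free. By Step 1, every divergence-free field is therefore a sum of local divergence-free fields and a divergence-free field of the form
$$v'=\sum_Fc_Fb_F^2\,\mathbf n_F+\text{element bubbles}.$$

**Step 3: the skeleton.** The facet fluxes of $v'$ form a simplicial $(n-1)$-cocycle relative to $\partial\Omega$. By Lefschetz duality,
$$H^{n-1}(\overline\Omega,\partial\Omega;\mathbb R)\cong H_1(\Omega;\mathbb R)=0 .$$
So this cocycle is a linear combination of coboundaries of non-boundary $(n-2)$-faces $\tau$.

The coboundary of $\tau$ is the flux of a field $\psi_\tau\in\operatorname{span}\{b_F^2\mathbf n_F:F\supset\tau\}$. Its divergence has mean zero on each element and vanishes on the faces of codimension two. Hence $\psi_\tau-\mathcal B\operatorname{div}\psi_\tau$ is local and divergence-free.

Subtracting a combination of these fields from $v'$ leaves a sum of element bubbles, each of which is divergence-free. The local divergence-free fields therefore span the divergence-free subspace, and so they contain a basis. ∎

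## References

1. M. Ainsworth, C. Parker, *Unlocking the secrets of locking: finite element analysis in planar linear elasticity*, Comput. Methods Appl. Mech. Engrg. 395 (2022).
2. P. Alfeld, L. L. Schumaker, M. Sirvent, *On dimension and existence of local bases for multivariate spline spaces*, J. Approx. Theory 70 (1992).
3. D. N. Arnold, A. Mukherjee, L. Pouly, *Locally adapted tetrahedral meshes using bisection*, SIAM J. Sci. Comput. 22 (2000).
4. J. Bey, *Simplicial grid refinement: on Freudenthal's algorithm and the optimal number of congruence classes*, Numer. Math. 85 (2000).
5. P. D. Brubeck, Y. Liang, C. Parker, *Cohomology of finite element Stokes complexes on Alfeld splits*, arXiv:2605.31348.
6. M. Costabel, A. McIntosh, *On Bogovskiĭ and regularized Poincaré integral operators for de Rham complexes on Lipschitz domains*, Math. Z. 265 (2010).
7. S. Ding, P. Ming, H. Yu, Q. Zhu, *The Scott–Vogelius element is inf-sup stable on Freudenthal meshes for $k\ge4$*, arXiv:2609.25690.
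8. R. S. Falk, R. Winther, *The bubble transform: a new tool for analysis of finite element methods*, Found. Comput. Math. 16 (2016).
9. P. E. Farrell, L. Mitchell, L. R. Scott, *Two conjectures on the Stokes complex in three dimensions on Freudenthal meshes*, SIAM J. Sci. Comput. 46 (2024); arXiv:2211.05494.
10. B. Gräßle, N.-E. Bohne, S. Sauter, *The pressure-wired Stokes element: a mesh-robust version of the Scott–Vogelius element*, Numer. Math. 156 (2024).
11. J. Guzmán, A. Lischke, M. Neilan, *Exact sequences on Worsey–Farin splits*, Math. Comp. 91 (2022).
12. J. Guzmán, M. Neilan, *Inf-sup stable finite elements on barycentric refinements producing divergence-free approximations in arbitrary dimensions*, SIAM J. Numer. Anal. 56 (2018).
13. J. Guzmán, L. R. Scott, *The Scott–Vogelius finite elements revisited*, Math. Comp. 88 (2019).
14. J. Hu, Y. Liang, T. Lin, *Finite element complexes with trace structures: a unified framework for cohomology and bounded interpolation*, preprint (2025).
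15. H. Liang, F. Liu, *Uniform stability of Scott–Vogelius elements on three-dimensional Freudenthal meshes in degrees four and five*, arXiv:2609.29608.
16. R. Muñoz-Sola, *Polynomial liftings on a tetrahedron and applications to the h-p version of the finite element method in three dimensions*, SIAM J. Numer. Anal. 34 (1997).
17. M. Neilan, *Discrete and conforming smooth de Rham complexes in three dimensions*, Math. Comp. 84 (2015).
18. C. Parker, E. Süli, *Stability of high-order Scott–Vogelius elements for 2D non-Newtonian incompressible flow*, arXiv:2509.19488.
19. L. R. Scott, M. Vogelius, *Norm estimates for a maximal right inverse of the divergence operator in spaces of piecewise polynomials*, RAIRO Modél. Math. Anal. Numér. 19 (1985).
20. L. R. Scott, S. Zhang, *Finite element interpolation of nonsmooth functions satisfying boundary conditions*, Math. Comp. 54 (1990).
21. S. Zhang, *A new family of stable mixed finite elements for the 3D Stokes equations*, Math. Comp. 74 (2005).
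22. S. Zhang, *Divergence-free finite elements on tetrahedral grids for $k\ge6$*, Math. Comp. 80 (2011).
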